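\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tail}{\mathcal{T}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\title{Fourier transforms of overlapping self-affine measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every $p>0$ we find the growth rate of the $L^p$ norm of the Fourier transform of a self-affine Bernoulli convolution with distinct transcendental ratios, in any dimension. This gives the sharp threshold for $\widehat\mu\in L^p$ at almost every parameter. The main step is a formula, valid with no separation or arithmetic hypothesis, for integrals of products of a quasi-periodic function along the orbits of an expanding matrix with positive eigenvalues.
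\end{abstract}

\section{Introduction}

Let $\lambda_1,\ldots,\lambda_d\in(0,1)$ be distinct, and let $a_0,a_1,\ldots$ be independent copies of a non-constant random digit with finitely many integer values. We denote by $\mu_\lambda$ the distribution of
\[
\sum_{j=0}^\infty a_j\,(\lambda_1^j,\ldots,\lambda_d^j),
\]
and by $K_\lambda$ its support. With two equally likely digits, $\mu_\lambda$ is a \textit{self-affine Bernoulli convolution}; the classical ones correspond to $d=1$.

Shmerkin \cite{sh06} studied the planar two-digit family. A density can exist only if $\lambda_1\lambda_2\ge1/2$. He obtained an $L^2$ density almost everywhere in a part of the region $\lambda_1\lambda_2>1/2$, and a continuous density almost everywhere in a part of the region $\lambda_1\lambda_2>2^{-1/2}$. The restrictions come from the use of transversality.

For Hausdorff dimension such restrictions have disappeared. Following Hochman \cite{hochman}, Varj\'u \cite{varju} computed $\dim\mu_\lambda$ for all transcendental Bernoulli convolutions, and Rapaport and Ren \cite{rr} did so in $\R^d$. The exact overlaps conjecture on the line was recently proved by OpenAI \cite{openai} and by Kittle and Kogler \cite{kk}, and Rapaport \cite{rapaport} extended it to diagonal systems.

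Finer information on smoothness is carried by the $L^p$ norms of $\widehat\mu_\lambda$, whose study goes back to Strichartz \cite{strichartz}. The case $p=2$ is the problem of correlation dimension. On the line it was solved by Shmerkin \cite{sh19} under exponential separation, and other even values of $p$ reduce to it by taking convolution powers. For general $p$ there is no such reduction, because $|\widehat\mu_\lambda|^p$ is not the transform of a positive measure. Exact results have relied on transfer operators, as in the work of Fan and Lau \cite{fanlau} for $\lambda=1/2$.

We treat all $p$, all $d$ and all transcendental parameters. Put
\[
F(x)=\E\, e^{-2\pi i a_0x},\qquad m_p=\int_0^1|F(x)|^p\,dx,\qquad R_n=\prod_{i=1}^d[-\lambda_i^{-n},\lambda_i^{-n}].
\]

\begin{theorem}\label{th:main}
If $\lambda_1,\ldots,\lambda_d$ are distinct and transcendental, then for every $0<p<\infty$,
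\[
\lim_{n\to\infty}\left(\int_{R_n}|\widehat\mu_\lambda(\xi)|^p\,d\xi\right)^{1/n}=\max\left\{1,\frac{m_p}{\lambda_1\cdots\lambda_d}\right\}.
\]
\end{theorem}

The ratios may be algebraically dependent, and they may be arbitrarily well approximated by algebraic numbers. For two equally likely digits $m_p=\int_0^1|\cos\pi x|^p dx$, so $m_2=1/2$ and $m_1=2/\pi$.

\begin{corollary}\label{co:ae}
For almost every $\lambda\in(0,1)^d$ and every $p>0$,
\[
\lambda_1\cdots\lambda_d>m_p\ \Longrightarrow\ \widehat\mu_\lambda\in L^p,\qquad
\lambda_1\cdots\lambda_d<m_p\ \Longrightarrow\ \widehat\mu_\lambda\notin L^p .
\]
For two equally likely digits, $\mu_\lambda$ has an $L^2$ density almost everywhere in the whole region $\lambda_1\cdots\lambda_d>1/2$. Almost everywhere in the region $\lambda_1\cdots\lambda_d>2/\pi$ the density is H\"older continuous, and so $K_\lambda$ has interior points.
\end{corollary}

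The upper bound in Theorem \ref{th:main} is a special case of a result in which nothing is assumed about arithmetic or separation. Let $B$ be a $d\times d$ matrix whose eigenvalues are real and larger than $1$; repeated eigenvalues and Jordan blocks are allowed. Let $\pi:\R^d\to\R^k$ be linear, let $G$ be a function on $\T^k=\R^k/\Z^k$, and set
\[
P_n(t)=\prod_{j=0}^{n-1}G(\pi B^jt),\qquad Q=[-1,1]^d,\qquad \Delta=\det B .
\]
For a $B$-invariant subspace $W$ let $\Delta_W=\det(B|_W)$, with $\Delta_{\{0\}}=1$. Let $\mathcal M_{x+W}P_n$ be the mean value of the almost periodic function $P_n$ over the entire affine space $x+W$. Define
\[
S_n=\sup_{x\in\R^d}\int_{x+Q}P_n(t)\,dt,\qquad
A_n=\sup_W\,\sup_{x\in\R^d}\Big(\frac{\Delta_W}{\Delta}\Big)^n\mathcal M_{x+W}P_n .
\]

\begin{theorem}\label{th:general}
If $G$ is continuous and positive, then $\lim S_n^{1/n}$ and $\lim A_n^{1/n}$ exist and are equal.
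\end{theorem}

When $P_n$ is expanded in exponentials, a mean value retains only the frequencies that vanish exactly on $W$. An integral over a cube is also affected by all the small frequencies, and typically there are exponentially many of them. Theorem \ref{th:general} says that these near coincidences do not change the growth rate. It is thus an exact overlaps theorem for weights whose Fourier coefficients may have any sign.

The proof takes place in frequency space. We replace the orbit $(\pi B^jt)_j$ by a stationary process on $\T^k$, translate the process by a random orbit, and ask how much of the translation can be recovered. In the directions where recovery fails, tail events turn out to be translation invariant (Lemma \ref{le:invariance}). This replaces the usual inverse theorems. To pass from invariance to an entropy estimate we use many independent copies of the process. That step is a dual form of the idea in \cite{openai,kk} that a sum of $M$ copies of a block of $n$ digits has entropy $O(n\log M)$. The lower bound in Theorem \ref{th:main} needs a separate argument, which feeds the upper bound back into a random construction of frequencies.

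Theorem \ref{th:general} is proved in Section \ref{sec:upper}, and the other two results in Section \ref{sec:lower}. Section \ref{sec:ext} treats $p=2$ for arbitrary parameters and digits, and lists what we leave open.

\section{Products along expanding orbits}\label{sec:upper}

Write $V=\R^d$. The real powers $B^s$ are well defined, and for $s\neq0$ they have the same invariant subspaces as $B$. Let $\Omega=(\T^k)^\Z$, with the shift $(\sigma x)_j=x_{j+1}$, and let
\[
\iota:V\to\Omega,\qquad \iota t=(\pi B^jt\bmod 1)_{j\in\Z}.
\]
Then $\sigma\iota=\iota B$. For an invariant subspace $W$, let $\Omega_W$ be the closure of $\iota(W)$, and let $U_W$ be a Haar distributed element of this compact group. Put $G_n(x)=\prod_{j=0}^{n-1}G(x_j)$. For continuous $G$, Weyl's criterion gives
\[
S_n=\max_{x\in\Omega_V}\int_QG_n(x+\iota t)\,dt,\qquad
A_n=\sup_W\max_{x\in\Omega_V}\Big(\frac{\Delta_W}{\Delta}\Big)^n\E\,G_n(x+U_W).
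\]

We write $h$ for differential entropy and $I$ for mutual information, and use their basic properties freely (see \cite{gray}). In particular, $I(Z;Z+Z')=h(Z+Z')-h(Z')$ for independent $Z,Z'$. For a random $Z\in\Omega$ we write $Z_J=(Z_j)_{j\in J}$ and $h_n(Z)=h(Z_{[0,n)})$. Random objects introduced separately are independent unless we say otherwise.

Fix a smooth positive probability density $\kappa$ on $\T^k$, and let $N\in\Omega$ have independent coordinates with density $\kappa$.

\begin{definition}
A smoothed process is a process $X=X^0+N$, where $X^0$ is a stationary random element of $\Omega$.
\end{definition}

The noise has two uses. First, $h_n(Z+N)$ lies between $nh(N_0)$ and $0$, and is a weakly continuous function of the law of $Z$. Second, the relative entropy of $\kappa(\cdot-z)$ with respect to $\kappa$ is $O(\|z\|^2)$, where $\|z\|$ is the distance to $0$ in $\T^k$. Hence
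\begin{equation}\label{eq:noise}
h_n(X+Z)-h_n(X)\le I\big(Z;(N+Z)_{[0,n)}\big)\le C\sum_{j=0}^{n-1}\E\|Z_j\|^2 .
\end{equation}

Let $(b_u)_{u\in\R}$ be a standard Brownian motion in $V$, and set
\[
\tau_s=\int_s^\infty B^{-u}\,db_u,\qquad \zeta_j=\tau_j-\tau_{j+1}.
\]
The law of the process $(B^r\tau_{s+r})_s$ does not depend on $r$. Replacing $b$ by its orthogonal projections to $W$ and $W^\perp$ splits $\tau_s$ into independent parts $\tau_s^W+\tau_s^\perp$. If $W$ is invariant, $\tau^W_s$ is a non-degenerate Gaussian vector in $W$.

For a smoothed process $X$ define
\[
Y=X+\iota\tau_0,\qquad \beta(X)=I(\zeta_0;Y)\le I(\zeta_0;\tau_0)=\log\Delta .
\]
Write $\zeta_{<n}=(\zeta_0,\ldots,\zeta_{n-1})$. The chain rule and stationarity give
\begin{equation}\label{eq:chain}
I(\zeta_{<n};Y)=\sum_{j=0}^{n-1}I(\zeta_j;X+\iota\tau_j)=n\beta(X).
\end{equation}
The main estimate of the paper is the following.

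\begin{proposition}\label{pr:key}
For every ergodic smoothed process $X$ there is an invariant subspace $W$ such that
\[
n\beta(X)\ge n\log(\Delta/\Delta_W)+h_n(X+U_W)-h_n(X)-o(n).
\]
\end{proposition}

Three lemmas are needed. Let $\tail$ be the tail $\sigma$-algebra of $\Omega$, consisting of the Borel sets that for every $r$ depend only on $(x_j)_{j\ge r}$. It is preserved by $\sigma$ and by all translations. Given $X$, choose $T_1,T_2,\ldots\in\tail$ that approximate every tail set in measure, for the law of $X$, and put
\[
\alpha=(\ind_{T_i}(X))_{i\ge1}.
\]

\begin{lemma}\label{le:tail}
For every smoothed process, $I(\zeta_{<n};Y,\alpha)=n\beta(X)$.
\end{lemma}
\textit{Proof}. As $\tail$ is shift invariant, the argument for (\ref{eq:chain}) shows that the left side equals $n\beta'$, where $\beta'=I(\zeta_0;Y,\alpha)\ge\beta(X)$.

The increments $h_{n+1}(X)-h_n(X)$ decrease to a finite limit $h_\infty$. Therefore
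\[
I(X_{[0,n)};\alpha)\le\lim_{m\to\infty}I(X_{[0,n)};X_{[n,n+m)})=h_n(X)-nh_\infty=o(n).
\]
Fix $L$ and let $J=[-L,n+L)$. By the chain rule,
\begin{align*}
nI(\zeta_0;Y_{[-L,L]},\alpha)&\le I(\zeta_{<n};Y_J,\alpha)\\
&\le I(\zeta_{<n};Y_J)+I(X_J;\alpha)\le n\beta(X)+o(n).
\end{align*}
Letting $n\to\infty$ and then $L\to\infty$ gives $\beta'\le\beta(X)$. $\blacksquare$

\medskip

The next lemma turns non-uniqueness into invariance, in the spirit of measure rigidity arguments such as \cite{host}.

\begin{lemma}\label{le:invariance}
If $X$ is ergodic, there is an invariant subspace $W$ such that:
\begin{enumerate}
\item $\tau_0\bmod W$ is almost surely a function of $(Y,\alpha)$.
\item For every $T\in\tail$, almost surely the function $s\mapsto\ind_T(X+\iota s)$ is constant Lebesgue almost everywhere on $W$.
\end{enumerate}
\end{lemma}
\textit{Proof}. Let $(X',\tau')$ be a conditionally independent copy of $(X,\tau_0)$ given $(Y,\alpha)$, and let $v=\tau_0-\tau'$. Then $X'=X+\iota v$. Let $W$ be the smallest invariant subspace that contains $v$ almost surely. Two conditionally independent copies of $\tau_0$ agree modulo $W$, which proves the first claim.

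The processes $X$ and $X'$ have the same law and belong to the same sets $T_i$. Hence $\ind_T(X)=\ind_T(X')$ almost surely, for each $T\in\tail$. For $x\in\Omega$ consider the closed subgroup
\[
\Gamma_T(x)=\{u\in W:\ \ind_T(x+\iota(s+u))=\ind_T(x+\iota s)\text{ for a.e. }s\in W\}.
\]
Each $T-\iota s$ is a tail set, so by Fubini's theorem $v\in\Gamma_T(X)$ almost surely. Note also that
\begin{equation}\label{eq:equivariance}
\Gamma_{\sigma^mT}(\sigma^mx)=B^m\Gamma_T(x).
\end{equation}
We must show that $\Gamma_T(X)=W$ almost surely.

Take a countable family of closed balls whose interiors form a base of $W$, and call such a ball $D$ \textit{charged} if $\PP(v\in D)>0$. For a charged ball, the set of $x$ with $\PP(v\in D\mid X=x)>0$ has positive measure. For almost every $x$ in this set, $D$ meets all the groups $\Gamma_{\sigma^mT}(x)$. By ergodicity and (\ref{eq:equivariance}), almost every $x$ therefore has this property: for every charged $D$, the group $\Gamma_T(x)$ meets $B^{-m}D$ for infinitely many $m\ge0$.

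Fix such an $x$ and suppose that $\Gamma_T(x)\ne W$. Then some non-zero linear functional $\ell$ on $W$ takes integer values on $\Gamma_T(x)$. Since the eigenvalues of $B$ are positive, the Jordan form shows that $\ell B^{-m}/\|\ell B^{-m}\|$ converges to an eigenfunctional $\ell_\infty$ of $B|_W$. Its kernel is a proper invariant subspace of $W$, so by minimality some charged ball $D$ misses this kernel. For all large $m$ we then have $0<|\ell|<1$ on $B^{-m}D$, a contradiction. $\blacksquare$

\medskip

In the third lemma we differentiate entropy along a Gaussian smoothing. Kittle \cite{kittle} used this device for self-similar measures.

\begin{lemma}\label{le:haar}
If $X$ is a smoothed process and $W$ has the second property in Lemma \ref{le:invariance}, then
\[
h_n(X+U_W)\le h_n(X+\iota\tau_0^W)+o(n).
\]
\end{lemma}
\textit{Proof}. We may assume $W\ne\{0\}$. In this proof we write $\tau$ for $\tau^W$, and $\tau'$ is an independent copy of it.

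\textit{Step 1: distant coordinates are weakly correlated with $\tau_0$.} For $r\in\R$ and $z\in W$, let $P^r_z$ be the law of $(X+\iota B^r(z+\tau_0'))_{[0,\infty)}$, and let $P^r=\E P^r_{\tau_0}$. Using the total variation norm, put
\[
\delta(r)=\E\|P^r_{\tau_0}-P^r\|^2 .
\]
This function is continuous. By stationarity, adding a positive integer $m$ to $r$ amounts to discarding the first $m$ coordinates. The hypothesis implies that the laws $P^r_z$, $z\in W$, all agree on $\tail$. So the reverse martingale theorem gives $\delta(r+m)\downarrow0$ as $m\to\infty$. By Dini's theorem, $\delta(r)\to0$ as $r\to\infty$.

Let $Z=(X+\iota B^r(\tau_0+\tau'_0))_{[0,n)}$, and let $\psi=\psi(\tau_0)$ have mean $0$ and variance $1$. Then $\|\E[\psi|Z]\|_1\le\delta(r)^{1/2}$. Gaussian hypercontractivity \cite{nelson}, with correlation $2^{-1/2}$, gives
\[
\|\E[\psi|Z]\|_3\le\|\E[\psi|\tau_0+\tau'_0]\|_3\le1 .
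\]
By H\"older's inequality $\|\E[\psi|Z]\|_2\le\delta(r)^{1/8}$. Passing to the adjoint operator, we get for every $n$ and every $\varphi(Z)$ of mean zero
\begin{equation}\label{eq:maxcor}
\E\big|\E[\varphi(Z)|\tau_0]\big|^2\le\delta(r)^{1/4}\,\E|\varphi(Z)|^2 .
\end{equation}

\textit{Step 2: comparison with $M$ copies.} Fix $M\ge2$, and choose $r_0>0$ such that $M\delta(r)^{1/4}\le1$ for $r\ge r_0$. Let $X^1,\ldots,X^M$ be independent copies of $X$, and put
\[
H(r)=h_n\big(X+\iota(\tau_{-r}+\tau'_{-r})\big),\qquad
H_M(r)=h\Big(\big((X^i+\iota\tau_{-r})_{[0,n)}\big)_{i\le M}\Big).
\]
The density $f$ of $Z$ satisfies $\partial_rf=\sum_e\partial_e^2f$. Here $e$ runs over an orthonormal basis of $W$, and $\partial_e$ is the derivative in the direction $(\pi B^{j+r}e)_{0\le j<n}$. Thus $H'(r)=\sum_e\int(\partial_ef)^2/f$. Let $\chi=\Sigma^{-1}\tau_0$, where $\Sigma$ is the covariance of $\tau_0$ in $W$. Integration by parts in $\tau_0$ gives $(\partial_ef/f)(Z)=-\E[\langle\chi,e\rangle|Z]$. Hence
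\[
H'(r)=\E|\varphi(Z)|^2,\qquad\text{where }\varphi(Z)=\E[\chi|Z].
\]
The same computation, with one Gaussian summand in place of two, gives
\[
2H_M'(r)=\E\Big|\E\big[\chi\,\big|\,(X^i+\iota B^r\tau_0)_{[0,n)},\ i\le M\big]\Big|^2 .
\]
Add to the $i$-th of these observations its own copy of $\iota B^r\tau'_0$. This produces copies $Z^1,\ldots,Z^M$ of $Z$ that are independent given $\tau_0$. Let $\Phi=\sum_i\varphi(Z^i)$. Then $\E\langle\chi,\Phi\rangle=MH'(r)$, and for $r\ge r_0$ inequality (\ref{eq:maxcor}) gives
\[
\E|\Phi|^2\le\big(M+M^2\delta(r)^{1/4}\big)H'(r)\le2MH'(r).
\]
By Cauchy--Schwarz, $(\E\langle\chi,\Phi\rangle)^2\le2H_M'(r)\,\E|\Phi|^2$. We conclude that
\begin{equation}\label{eq:copies}
H'(r)\le\frac4M H_M'(r)\qquad(r\ge r_0).
\end{equation}

\textit{Step 3: integration.} The number $H_M(r)-Mh_n(X)\ge0$ is the information that the $M$ observations carry about $(\iota\tau_{-r})_{[0,n)}$. Round this point of $\T^{kn}$ to the grid of mesh $1/M$. The rounded point has entropy at most $kn\log M$. Given its value, the remaining information is at most $M\cdot CnM^{-2}$, as in (\ref{eq:noise}). So $H_M$ varies by at most $Cn\log M$ in total, with $C$ independent of $M$ and $n$.

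As $r\to\infty$, $\iota(\tau_{-r}+\tau'_{-r})$ converges in law to $U_W$, as one checks on characters. Integrating (\ref{eq:copies}) therefore gives
\[
h_n(X+U_W)\le H(r_0)+4Cn\,\frac{\log M}{M}.
\]
Finally, $\tau_{-r_0}+\tau'_{-r_0}=\tau_0+\gamma$ with $\gamma$ an independent Gaussian vector in $W$. Hence $H(r_0)-h_n(X+\iota\tau_0)\le I(\gamma;\tau_0+\gamma)$, which is finite and independent of $n$. Since $M$ is arbitrary, the lemma follows. $\blacksquare$

\medskip

\textit{Proof of Proposition \ref{pr:key}}. Take $W$ from Lemma \ref{le:invariance}, and put $\xi'=\tau_0^W-\tau_n^W$ and $\xi''=\tau_0^\perp-\tau_n^\perp$. Both $\zeta_{<n}$ and $(\xi',\xi'')$ affect $(Y,\alpha)$ only through $\tau_0-\tau_n$. So by Lemma \ref{le:tail},
\[
n\beta(X)=I(\xi'';Y,\alpha)+I(\xi';Y,\alpha\mid\xi'').
\]
Let a bar denote reduction modulo $W$. Since $\bar\tau_0$ is a function of $(Y,\alpha)$, the first term is at least
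\[
I(\xi'';\bar\tau_0)=h(\bar\tau_0)-h(\bar\tau_n)=n\log(\Delta/\Delta_W).
\]
The second term is at least
\[
h_n\big(X+\iota(\tau_0^W+\tau_n^\perp)\big)-h_n(X+\iota\tau_n)\ge h_n(X+\iota\tau_0^W)-h_n(X)-C.
\]
Here we used (\ref{eq:noise}) and the boundedness of $\sum_{j<n}\E|\pi B^j\tau_n|^2$. Now apply Lemma \ref{le:haar}. $\blacksquare$

\medskip

\textit{Proof of Theorem \ref{th:general}}. It suffices to show that $S_n\ge e^{-o(n)}A_n$ and that $\limsup S_n^{1/n}\le\liminf A_n^{1/n}$.

For the first inequality, fix $W$ and $x$. Integrate $G_n(x+\iota t)$ over the points $t=w+B^{-n}u$, where $w\in W$, $|w|\le R$, and $u\in W^\perp$, $|u|\le1$. The Jacobian of this parametrization is $(\Delta_W/\Delta)^n$. By uniform continuity of $\log G$, dropping $u$ changes the integrand by a factor $e^{o(n)}$, uniformly in all the data. For $R\ge1$ the region is covered by $CR^{\dim W}$ translates of $Q$. Letting $R\to\infty$ gives $S_n\ge e^{-o(n)}A_n$.

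For the second inequality we begin as in the usual proof of the variational principle. Let $\Lambda=\limsup n^{-1}\log S_n$. Take $x\in\Omega_V$ attaining $S_n$, and let $t$ be a random point of $Q$ with density $G_n(x+\iota t)/S_n$. Then
\[
\log S_n=\E\log G_n(x+\iota t)+h(t),
\]
and
\[
h(t)\le h(t+\tau_n)=h(t+\tau_0)-\sum_{j=0}^{n-1}I(\zeta_j;t+\tau_j),
\]
where $h(t+\tau_0)\le C$. Let $Z^n=\sigma^J(x+\iota t)$, with $J$ uniform in $\{0,\ldots,n-1\}$. For every $L$, data processing and the independence of $J$ and $\zeta_0$ give
\begin{align*}
\frac1n\sum_{j=0}^{n-1}I(\zeta_j;t+\tau_j)&\ge I\big(\zeta_0;(Z^n+N+\iota\tau_0)_{[-L,L]}\mid J\big)\\
&\ge I\big(\zeta_0;(Z^n+N+\iota\tau_0)_{[-L,L]}\big).
\end{align*}
The last expression is a difference of two entropies, each continuous in the law of $Z^n$. Along a subsequence that realizes $\Lambda$, $Z^n$ converges in law to a stationary $X^0\in\Omega_V$. Letting $n\to\infty$ and then $L\to\infty$, we obtain for $X=X^0+N$
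\begin{equation}\label{eq:variational}
\Lambda\le\E\log G(X^0_0)-\beta(X).
\end{equation}

The ergodic components of $X$ are obtained by adding $N$ to those of $X^0$. The component of $X$ is determined by forward Birkhoff averages, so it is a function of $\alpha$. By Lemma \ref{le:tail}, $\beta(X)=I(\zeta_0;Y,\alpha)$ is then at least the average of $\beta$ over the components. We may therefore assume that $X$ is ergodic in (\ref{eq:variational}).

Take $W$ from Proposition \ref{pr:key}, and now let $n$ be arbitrary. Let $f$ be the density of $X_{[0,n)}$. Write $\bar f$ and $\bar G_n$ for the averages of $f$ and $G_n$ over translations by $U_W$. Since $\int G_n\bar f/\bar G_n=1$, Jensen's inequality gives $\E\log(G_n\bar f/(\bar G_nf))(X)\le0$. In other words,
\[
\E\log G_n(X)-h_n(X+U_W)+h_n(X)\le\E\log\bar G_n(X).
\]
Put $\eps=\E\sup_y|\log G(y+N_0)-\log G(y)|$. Replacing $X$ by $X^0$ changes each of the two expectations by at most $\eps n$. Combining this with (\ref{eq:variational}) and Proposition \ref{pr:key},
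\[
n\Lambda\le\log A_n+2\eps n+o(n).
\]
We can make $\eps$ as small as we like by concentrating $\kappa$ near $0$. $\blacksquare$

\begin{definition}
The pair $(B,\pi)$ is free if $\Omega_W=\Omega$ for every invariant subspace $W\ne\{0\}$.
\end{definition}

By Kronecker's theorem this means that, for every eigenvector $w$ with eigenvalue $\theta$, the numbers $\theta^j(\pi w)_i$ ($j\in\Z$, $1\le i\le k$) are rationally independent.

\begin{corollary}\label{co:upper}
If $(B,\pi)$ is free and $G\ge0$ is bounded and upper semicontinuous, then
\[
\limsup_{n\to\infty}\Big(\sup_{x\in\Omega}\int_QG_n(x+\iota t)\,dt\Big)^{1/n}\le\max\Big\{\int_{\T^k}G,\ \frac{\max G}{\Delta}\Big\}.
\]
\end{corollary}
\textit{Proof}. If $G$ is continuous and positive, the right side equals $A_n^{1/n}$ for every $n$. In general, approximate $G$ from above by such functions. $\blacksquare$

\section{Lower bounds and absolute continuity}\label{sec:lower}

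Theorem \ref{th:general} concerns the cube on which the product has the largest integral. For the Fourier transform we need the cube at the origin. We show that, when the first term in Corollary \ref{co:upper} dominates, all cubes give the same rate.

\begin{theorem}\label{th:lower}
Let $(B,\pi)$ be free, and let $g=|F|^p$, where $F$ is a trigonometric polynomial on $\T^k$ and $p>0$. Suppose that $\int g=1$ and $\max g<\Delta$. Then for every $\delta>0$,
\[
\lim_{n\to\infty}\frac1n\log\int_{\delta Q}g_n(x+\iota t)\,dt=0,
\]
uniformly in $x\in\Omega$.
\end{theorem}

We first fix some constants. Let $w$ be an eigenvector of $B$, with eigenvalue $\theta$. The entire functions $u\mapsto F(y+u\pi w)$, $y\in\T^k$, form a compact family, and by freeness none of them vanishes identically. Factoring out their boundedly many zeros near $[0,1]$, we see that
\[
\sup_y\int_0^1\big(\log g(y+u\pi w)\big)^2du<\infty .
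\]
Hence $\log g\in L^2(\T^k)$. Integrating along segments parallel to $w$, we also find that the mean of $|\log g(y+\pi B^jt)|$ over $t\in\eta Q$ is at most $C(1+\eta^{-1}\theta^{-j})$.

We work with blocks $y\in\T^{kL}$ of a large length $L$, and when $\iota t$ is added to a block we keep its coordinates $0,\ldots,L-1$. By the above and Jensen's inequality there is $C_1$, independent of $\eta$, such that $g\le e^{C_1}$ and
\begin{equation}\label{eq:jensen}
Z_a(y):=\frac1{|\eta Q|}\int_{\eta Q}g_L(y+\iota t)^a\,dt\ge e^{-aC_1L}
\end{equation}
for all $y$, all $a>0$ and all $L\ge L_0(\eta)$. Fix $s\in(0,1)$ with $e^{2sC_1}<\Delta$.

The zeros of $F$ make $g_L$ sensitive to small changes of $t$. We therefore use
\[
\tilde g(y)=\min_{u\in5\eta Q}g_L(y+\iota B^{-L}u),\qquad
\tilde Z_a(y)=\int_{3\eta Q}\tilde g(y+\iota t)^a\,dt .
\]

\begin{lemma}\label{le:robust}
If $\eta$ is small enough, there is $c>0$ such that $\tilde Z_a(y)\ge cZ_a(y)$ for $a\in\{s,1\}$, all large $L$ and all $y$.
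\end{lemma}
\textit{Proof}. Put $q=pa$ and $P(t)=\prod_{j<L}F(y_j+\pi B^jt)$. Let $\omega$ be the convolution of $\ind_{2\eta Q}$ with the probability density proportional to $\prod_i(\sin t_i/t_i)^{2L^2}$. Then $0\le\omega\le1$. For large $L$ we have $\omega\ge1/2$ on $\eta Q$, and
\begin{equation}\label{eq:omega}
\omega(t)\le e^{-c(\eta)L^2}(1+|t|)^{-L}\qquad\text{for }t\notin\tfrac52\eta Q .
\end{equation}

The Fourier transform of $f(u)=(P\omega)(B^{-L}u)$ is supported in a compact set independent of $L$, $y$ and $\eta$. For such $f\in L^q$, $0<q<\infty$, the Plancherel--P\'olya maximal inequality \cite[\S1.3.1, \S1.4.1]{triebel} states that
\[
\int\sup_{u'\in Q}|\nabla f(u+u')|^q\,du\le C\int|f|^q ,
\]
with $C$ depending only on $q$ and the compact set. Let $f_*(u)=\min_{u'\in5\eta Q}|f(u+u')|$. The mean value theorem gives
\[
\int|f|^q\le C\int f_*^q+C\eta^q\int|f|^q ,
\]
and so $\int|f|^q\le2C\int f_*^q$ if $\eta$ is small.

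Return to the variable $t=B^{-L}u$. The integral of $|f|^q$ becomes at least $2^{-q}|\eta Q|Z_a(y)$. The integral of $f_*^q$ over $t\in3\eta Q$ is at most $\tilde Z_a(y)$. By (\ref{eq:omega}), its integral over the complement is at most $e^{-c'L^2}$, which is negligible by (\ref{eq:jensen}). $\blacksquare$

\medskip

Fix such an $\eta$, with $5\eta\le\min(\delta,1)$. The next lemma uses the martingale estimate familiar from the study of random partition functions.

\begin{lemma}\label{le:typical}
For every $\eps>0$, the Haar measure of $\{y\in\T^{kL}:Z_1(y)\le e^{-\eps L}\}$ tends to $0$ as $L\to\infty$.
\end{lemma}
\textit{Proof}. Let $y$ be Haar distributed. Then $\E Z_1=1$, and $Z_1\le e^{o(L)}$ everywhere by Corollary \ref{co:upper}.

Let $Z^{(j)}$ be defined like $Z_1$, but without the $j$-th factor, and put $\rho_j=\log(Z_1/Z^{(j)})$. The quotient is an average of $g(y_j+\cdot)$ against a probability measure that does not depend on $y_j$. So $\rho_j\le C_1$, and by Jensen's inequality $\int\rho_j^2\,dy_j\le C$. The martingale differences of $\log Z_1$ are
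\[
\E[\rho_j|y_0,\ldots,y_j]-\E[\rho_j|y_0,\ldots,y_{j-1}].
\]
They are bounded above and have bounded conditional variance. Therefore, for $0<a\le1$,
\[
1=\E Z_1\le e^{o(L)}\,\E (Z_1)^a\le\exp\big(o(L)+a\,\E\log Z_1+Ca^2L\big).
\]
As $a$ is arbitrary, $\E\log Z_1\ge-o(L)$. Since $\log Z_1\le o(L)$ everywhere, Markov's inequality finishes the proof. $\blacksquare$

\medskip

\textit{Proof of Theorem \ref{th:lower}}. The upper bound follows from Corollary \ref{co:upper}. For the lower bound we choose $t$ at random, one block at a time. The difficulty is that the blocks we meet are not Haar distributed, so Lemma \ref{le:typical} does not apply to them directly. A second use of Corollary \ref{co:upper} will show that few of them are exceptional.

Take $\eps>0$ with $e^\eps\max g<\Delta$, put $K=(3\cdot5^d)^{1/\eps}$, and let $L$ be large. Below, the constants $C$ do not depend on $L$, $n$ or $x$. Call a block $y$ \textit{bad} if $Z_1(y)\le e^{-\eps L}$. Consider the probability densities
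\[
q_a(r|y)=\tilde g(y+\iota r)^a/\tilde Z_a(y),\qquad r\in3\eta Q,
\]
which are continuous in $(r,y)$. Let $q=q_s$ if $y$ is bad, and $q=q_1$ otherwise. We claim that
\begin{equation}\label{eq:score}
\int q(r|y)\log\frac{\tilde g(y+\iota r)}{q(r|y)}\,dr\ge
\begin{cases}-C_1L-C&\text{if $y$ is bad},\\ -\eps L-C&\text{otherwise}.\end{cases}
\end{equation}
Indeed, for $q=q_a$ the integral equals $a^{-1}\log\tilde Z_a(y)+(a^{-1}-1)\int q_a\log q_a$, and $\int q_a\log q_a\ge-\log|3\eta Q|$. So (\ref{eq:score}) follows from Lemma \ref{le:robust} and (\ref{eq:jensen}).

Fix $x\in\Omega$, and let $x^i(t)$ be the block of $x+\iota t$ with indices in $[iL,(i+1)L)$. Given $u_i\in\eta Q$ and $r_i\in3\eta Q$ for $0\le i<n$, and $t_n\in\eta Q$, define
\[
t_i=u_i+r_i+B^{-L}t_{i+1}\in5\eta Q,\qquad y_i=x^i(t_0)-\iota(r_i+B^{-L}t_{i+1}).
\]
Since $x^i(t+B^{-iL}u)=x^i(t)+\iota u$, the block $y_i$ depends only on the variables $u_0,r_0,\ldots,u_{i-1},r_{i-1},u_i$. We may therefore choose $u_0,r_0,u_1,r_1,\ldots,t_n$ in this order, taking $u_i$ and $t_n$ uniformly and $r_i$ with density $q(\cdot|y_i)$. The joint density is
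\[
|\eta Q|^{-n-1}\prod_{i<n}q(r_i|y_i).
\]
We shall twice replace the variables $u_0,\ldots,u_{n-1}$ by $t_0,\ldots,t_{n-1}$. This substitution is linear and has Jacobian $1$.

Let $\nu$ be the number of bad blocks among $y_0,\ldots,y_{n-1}$. Put
\[
q^*=\ind_{\{Z_1\ge e^{-\eps L}\}}\,q_1+K\,\ind_{\{Z_1\le e^{-\eps L}\}}\,q_s,
\]
\[
H(z)=\int_{5\eta Q}\int_{3\eta Q}q^*\big(r\,\big|\,z-\iota(r+B^{-L}t)\big)\,dr\,dt .
\]
After the substitution, and for fixed $t_0$, the $i$-th factor of the density involves only $r_i$ and $t_{i+1}$. Thus
\begin{equation}\label{eq:bad}
\E K^{\nu}\le|\eta Q|^{-n-1}\int_{5\eta Q}\prod_{i<n}H(x^i(t))\,dt .
\end{equation}
The function $H$ is upper semicontinuous on $\T^{kL}$. For large $L$, Lemma \ref{le:typical} gives $\int H\le2|5\eta Q|$, while Lemma \ref{le:robust} and (\ref{eq:jensen}) give
\[
\max H\le C(e^\eps\max g)^L+CKe^{2sC_1L}\le|5\eta Q|\,\Delta^L .
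\]
The pair formed by $B^L$ and $(\pi,\pi B,\ldots,\pi B^{L-1})$ is free. Applying Corollary \ref{co:upper} to this pair and to $H$, we deduce from (\ref{eq:bad}) that $\E K^\nu\le(3\cdot5^d)^n$ for large $n$, uniformly in $x$. By Jensen's inequality, $\E\nu\le\eps n$.

On the other hand, $g_L(x^i(t_0))\ge\tilde g(y_i+\iota r_i)$ by the definition of $\tilde g$. The same substitution therefore yields
\[
\int_{5\eta Q}g_{nL}(x+\iota t)\,dt\ge C^{-n}\,\E\prod_{i<n}\frac{\tilde g(y_i+\iota r_i)}{q(r_i|y_i)} .
\]
By Jensen's inequality and (\ref{eq:score}), the logarithm of the right side is at least
\[
-Cn-\eps Ln-C_1L\,\E\nu\ \ge\ -nL\big(C/L+(1+C_1)\eps\big).
\]
As $g$ is bounded, a length that is not a multiple of $L$ can be rounded up at the cost of a constant factor. Let $n\to\infty$, then $L\to\infty$, and then $\eps\to0$. $\blacksquare$

\medskip

\textit{Proof of Theorem \ref{th:main}}. Let $B$ be diagonal with entries $1/\lambda_i$, and let $\pi t=t_1+\cdots+t_d$. The eigenvectors lie on the coordinate axes and the eigenvalues are transcendental, so $(B,\pi)$ is free. We have $\widehat\mu_\lambda(\xi)=\prod_{j\ge0}F(\pi B^{-j}\xi)$ and $R_n=B^nQ$. With $G=|F|^p$, this gives
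\[
\int_{R_n}|\widehat\mu_\lambda|^p=\Delta^n\int_Q|\widehat\mu_\lambda(B^{-1}t)|^p\,G_{n+1}(\iota t)\,dt .
\]
Since $\max G=1$, the upper bound follows from Corollary \ref{co:upper}. If $\Delta m_p\le1$ the lower bound is clear, because the integrals increase with $n$. If $\Delta m_p>1$, apply Theorem \ref{th:lower} to $g=G/m_p$, with $\delta\le1$ so small that $|\widehat\mu_\lambda(B^{-1}t)|\ge1/2$ on $\delta Q$. $\blacksquare$

\medskip

\textit{Proof of Corollary \ref{co:ae}}. The second implication is immediate from Theorem \ref{th:main}. For the first we add power Fourier decay, following an idea of \cite{sh14}. Solomyak \cite[Theorem 1.2]{solomyak} proved that for almost every diagonal contraction, each homogeneous self-affine measure with that linear part which is not carried by a hyperplane satisfies $|\widehat\mu(\xi)|=O(|\xi|^{-c})$ for some $c>0$. This covers $\mu_\lambda$, as the $\lambda_i$ are distinct.

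If $\lambda_1\cdots\lambda_d>m_p$, choose $q<p$ with $\lambda_1\cdots\lambda_d>m_q$. On $R_{n+1}\setminus R_n$ the integral of $|\widehat\mu_\lambda|^q$ is at most $e^{o(n)}$, and $|\widehat\mu_\lambda|^{p-q}$ is exponentially small. Hence $\int(1+|\xi|)^\eps|\widehat\mu_\lambda|^p\,d\xi<\infty$ for some $\eps>0$. For $p=2$ this gives an $L^2$ density, and for $p=1$ a H\"older continuous one. $\blacksquare$

\section{Extensions and remarks}\label{sec:ext}

\subsection{Arbitrary parameters and digits}

For $p=2$, Theorem \ref{th:general} leads to a formula in terms of exact overlaps alone. Let $A$ be a matrix with all eigenvalues in $(0,1)$. Let $a_0,a_1,\ldots$ be independent digits, taking arbitrary values $v_1,\ldots,v_k\in\R^d$ with probabilities $p_1,\ldots,p_k$. Let $\mu$ be the law of $\sum_jA^ja_j$, let $\Sigma_n$ and $\Sigma'_n$ be independent copies of $\sum_{j<n}A^ja_j$, and let $B$ be the inverse transpose of $A$.

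\begin{corollary}\label{co:two}
With $W$ ranging over the $B$-invariant subspaces,
\[
\lim_{n\to\infty}\Big(\int_{B^nQ}|\widehat\mu|^2\Big)^{1/n}
=\lim_{n\to\infty}\ \sup_W\ \Delta_W\,\PP\big(\Sigma_n-\Sigma_n'\in W^\perp\big)^{1/n}.
\]
\end{corollary}
\textit{Proof}. Take $\pi t=(\langle t,v_l\rangle)_{l\le k}$ and $G(x)=|\sum_lp_le^{-2\pi ix_l}|^2$. The Fourier coefficients of $G$ are non-negative. Hence $\E\,G_n(x+U_W)$ is largest at $x=0$, where it equals $\PP(\Sigma_n-\Sigma_n'\in W^\perp)$. The coefficients of $G+\eps$ are at most $1+C\eps$ times those of $G$, so
\[
A_n(G)\le A_n(G+\eps)\le(1+C\eps)^nA_n(G).
\]
Let $\phi=\ind_{\delta Q}*\ind_{\delta Q}$ with $\delta$ small. Since $\widehat\phi\ge0$, the same comparison of coefficients gives
\[
S_n(G+\eps)\le C(1+C\eps)^n\int\phi(t)\,G_n(\iota t)\,dt .
\]
As in the proof of Theorem \ref{th:main}, the quantity $\Delta^{-n}\int_{B^nQ}|\widehat\mu|^2$ lies between $c\int\phi(t)G_{n+1}(\iota t)\,dt$ and $S_{n+1}(G+\eps)$. Apply Theorem \ref{th:general} to $G+\eps$ and let $\eps\to0$. $\blacksquare$

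\medskip

On the line this determines the correlation dimension of every homogeneous self-similar measure with positive ratio, without the separation hypothesis of \cite{sh19}. The proof of Theorem \ref{th:main} also applies to $\mu$, for every $p$, whenever the pair $(B,\pi)$ associated with a basis of the group generated by the digits is free.

\subsection{Limits of the method}

\begin{enumerate}
\item In Theorem \ref{th:main}, transcendence cannot be replaced by the absence of exact overlaps. For $d=1$, $\lambda=1/2$ and two equally likely digits, $\mu_\lambda$ is uniform on an interval. The limit for $p=1$ is then $1$, and not $4/\pi$. When $p$ is not even, integer relations of every height can matter, and the mean values in Theorem \ref{th:general} account for them.
\item For pairs that are not free and general $p$, we have treated only weights without zeros, and only the supremum over cubes. Complex eigenvalues are not covered, since Lemma \ref{le:invariance} uses the convergence of directions under $B^{-m}$.
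\item Theorem \ref{th:main} allows errors of size $e^{o(n)}$, so it does not give absolute continuity at every transcendental parameter. Also, the constant $2/\pi$ in Corollary \ref{co:ae} is sharp for the integrability of $\widehat\mu_\lambda$, but we do not claim that it is sharp for continuity of the density.
\end{enumerate}

\end{document}
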